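# Bin Packing with $m$ bins in deterministic time $2^{n-\Omega(n/m)}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Nederlof, Pawlewicz, Swennenhuis and Węgrzycki showed that Bin Packing with $n$ items and a fixed number $m$ of bins can be solved in randomized time $O^*(2^{(1-\sigma_m)n})$ for some $\sigma_m>0$. Later work increased $\sigma_m$ by sharpening the Littlewood–Offord estimate in their analysis, a route that cannot give more than order $m^{-6}$. We give a deterministic algorithm with $\sigma_m=\Omega(1/m)$, valid for all $m$ up to a constant times $\sqrt n$. We also solve classical Bin Packing, with any number of equal bins, in deterministic time $O^*(2^{n-\Omega(\sqrt n)})$. The main tool is a subset convolution algorithm that works inside the family of sets of a prescribed weight.

## 1. Introduction

An instance of Bin Packing consists of nonnegative integer weights $w_1,\dots,w_n$ and capacities $c_1,\dots,c_m$, written in binary. A *packing* is a partition $S_1,\dots,S_m$ of $[n]$, with empty parts allowed, such that $w(S_j):=\sum_{i\in S_j}w_i\le c_j$ for all $j$. The task is to decide whether a packing exists. The notation $O^*$ hides a polynomial in the input length whose degree is an absolute constant.

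### Previous results

Björklund, Husfeldt and Koivisto [2] solve the problem in time $O^*(2^n)$. The $O^*(m^{n/2})$ algorithm of Lenté et al. [12] is faster for $m\le3$. The main theorem of Nederlof, Pawlewicz, Swennenhuis and Węgrzycki [16] gives randomized time $O^*(2^{(1-\sigma_m)n})$ for every fixed $m$, with $\sigma_m$ exponentially small in a power of $m$.

Their proof uses the following estimate: if some sum is attained by $2^{(1-\varepsilon)n}$ subsets, then there are at most $2^{\delta(\varepsilon)n}$ subset sums. Jain, Sah and Sawhney [8] proved $\delta=O(\sqrt\varepsilon)$ and deduced $\sigma_m=\widetilde\Omega(m^{-12})$. Li [13] recently sharpened the estimate further and applied it to the same algorithm.

No improvement of this estimate can take the analysis of [16] beyond order $m^{-6}$. Its Case D requires $\delta=O(m^{-3})$, necessarily $\varepsilon\le\delta$, and its Case C saves only $O(\varepsilon^2)$ in the exponent.

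For an unbounded number of equal bins, faster algorithms are known when the bins hold few items. Nederlof [15] obtains time $O^*((2-\varepsilon)^n)$ when $m=\Omega(n)$. The recent Set Cover algorithms of Koana, Kumabe and Nederlof [10] and of Chen, Mao and Zhang [3] build on the announced refutations of the Exponential Time Hypothesis. The latter gives time $2^{o(n)}$ when every bin holds $o(\log n)$ items.

Dhar et al. [4] obtain time $O^*((2-\varepsilon)^n)$ for any number of bins, assuming the asymptotic rank conjecture. See [3, §1.3] for recent results against that conjecture.

### New results

**Theorem 1.** *Bin Packing with arbitrary capacities and $m\le 2^{-14}\sqrt n$ bins can be solved deterministically in time*
$$O^*\big(2^{(1-\sigma_m)n}\big),\qquad \sigma_m=2^{-26}/m .$$
*In particular, this bound holds for every fixed $m$.*

**Theorem 2.** *There is an absolute constant $c>0$ such that Bin Packing with any number of bins, having at most $c\sqrt n$ distinct capacities, can be solved deterministically in time $O^*(2^{n-c\sqrt n})$. In particular, this bound holds for any number of equal bins.*

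Theorem 1 improves the saving to $\Omega(1/m)$, removes the randomness, and lets $m$ grow with $n$. To my knowledge, Theorem 2 is the first unconditional superpolynomial improvement over $2^n$ for classical Bin Packing with no restriction on the weights or the number of bins. By binary search, it also applies to makespan minimization on identical machines.

The proofs use none of the recent satisfiability algorithms. The constants are not optimized, and the algorithms use exponential space. We do not resolve Question 2 of [16], which asks for time $O^*((2-\varepsilon)^n)$ with $\varepsilon$ independent of $m$.

### Method and credits

Call the family of all sets of a given weight a *fiber*. If some bins are exactly full, the union of their contents lies in a known fiber. In [16] this is used once, for sets of size about $n/2$. That algorithm then processes all subsets and supersets of these candidates, which loses most of the gain.

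We instead add one bin at a time, passing directly from one fiber to the next. If sets of at most $d$ items have more than $2^{d/20}$ distinct sums, then adding a bin with $d$ items takes time $O^*(2^{n-\Omega(d)})$ (Proposition 10). The proof uses a Littlewood–Offord inequality for sums of few items (Lemma 6). If there are fewer sums, we can afford to cut the bin in two and guess the weight of one part.

Rounding at a critical precision and cutting bins with large slack are ideas from [16]. Here each bin has its own precision, determined by its number of items. The Fourier comparison in Lemma 6 follows the method of Halász [6] and of Kahn, Komlós and Szemerédi [9]. Dissociated sets also appear in Li's estimate [13]. Lemma 7 is a halving argument of the kind used in discrepancy theory [14]. Section 6 adapts Koivisto's idea [11] of reordering the parts of a partition.

## 2. Preliminaries

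Logarithms are to base 2. We work on a random-access machine and store families in balanced search trees. We assume throughout that $n$ exceeds a suitable absolute constant; smaller instances are solved by Lemma 3 with $\mathcal G=2^{[n]}$. Fix
$$K=2^{18},\qquad \gamma=2^{-22}.$$

For $u\in\mathbb Z^n$ write $u(X)=\sum_{i\in X}u_i$. The *fibers* of $u$ are the families
$$H_v=\{X\subseteq[n]:u(X)=v\}.$$
For set families $\mathcal A,\mathcal B$ write
$$\mathcal A\sqcup\mathcal B=\{A\cup B: A\in\mathcal A,\ B\in\mathcal B,\ A\cap B=\emptyset\}.$$

We use the bound $\sum_{i\le s}\binom Ni\le(eN/s)^s$ for $1\le s\le N$, and three standard facts.

* **Hoeffding's inequality.** If $a\in\{-1,0,1\}^n$ has $t\geq 1$ nonzero entries and $\lambda\ge0$, then at most $2^ne^{-2\lambda^2/t}$ sets $X$ satisfy $a(X)\ge a([n])/2+\lambda$.
* **Meet in the middle** [7]. A fiber $H_v$ can be listed deterministically in time $O^*(2^{n/2}+|H_v|)$.
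* **Subset convolution** [1]. Given $\mathcal A,\mathcal B\subseteq2^E$, the family $\mathcal A\sqcup\mathcal B$ can be computed deterministically in time $O^*(2^{|E|})$.

The next lemma is the usual dynamic program over subsets, restricted to a given family. A *filling order* of a packing lists the items of the first bin, then those of the second bin, and so on.

**Lemma 3.** *Consider a sequence of bins, each with its own nonnegative weight vector and nonnegative capacity. Given $\mathcal G\subseteq2^{[n]}$ with $\emptyset\in\mathcal G$, one can find in time $O^*(|\mathcal G|)$ all $X\in\mathcal G$ that have a packing with a filling order whose prefixes all lie in $\mathcal G$.*

*Proof.* Let $L(X,j)$ be the least load of bin $j$ over such packings of $X$ into the first $j$ bins, or $\infty$ if there is none. Then $L(X,j)=0$ if $X=\emptyset$, or if $j>1$ and $L(X,j-1)<\infty$.

Otherwise the last item must go into bin $j$. For each $i\in X$ with $X\setminus\{i\}\in\mathcal G$, add the weight of $i$ in bin $j$ to $L(X\setminus\{i\},j)$. Then $L(X,j)$ is the least such value not exceeding the capacity, or $\infty$ if there is none. ∎

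Two further lemmas replace random choices by deterministic ones.

**Lemma 4.** *One can construct in polynomial time at most $2n$ vectors $\chi\in\{\pm1\}^n$ such that, for every ordering of $[n]$, one of them satisfies $|\chi(P)|\le2n^{3/4}$ for all prefixes $P$.*

*Proof.* Identify the items with distinct vectors in $\mathbb F_2^{\lceil\log n\rceil}$, and take $\chi_i=(-1)^{\langle a,i\rangle}$ for each $a$ in that space. For uniformly random $a$ we have $\mathbb E\,\chi(P)^2=|P|\le n$.

At most $\sqrt n$ nonempty prefixes have length divisible by $\lceil\sqrt n\rceil$. For some $a$, the sum of $\chi(P)^2$ over these prefixes is at most $n^{3/2}$. Every prefix differs from one of these, or from $\emptyset$, in at most $\sqrt n$ items. ∎

The following is a simple version of the separating families of [5].

**Lemma 5.** *Let $|U|\le\lceil n/4\rceil$ and let $s\ge1$ be an integer. In time $O^*(2^{20s}6^{|U|})$ one can construct $\mathcal D\subseteq2^U$ with $|\mathcal D|\le n2^{20s}$ and the following property. For all disjoint $A,B\subseteq U$ with $|A|\le s$ and $|B|\le Ks$, some $D\in\mathcal D$ contains $A$ and is disjoint from $B$.*

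*Proof.* Put each element in $D$ independently with probability $1/(K+1)$. A given pair $(A,B)$ is then separated with probability at least
$$(K+1)^{-s}(1+1/K)^{-Ks}\ge(e(K+1))^{-s}\ge2^{-20s}.$$
There are at most $3^{|U|}$ pairs. In each round, choose by exhaustive search a set separating the largest number of remaining pairs. After $n2^{20s}$ rounds, at most $3^{|U|}e^{-n}<1$ pairs remain. ∎

## 3. Sums of few items

In this section and the next, $u\in\mathbb Z^n$ is fixed. For $D\subseteq[n]$ define
$$\Sigma_s(D)=\{u(A):A\subseteq D,\ |A|\le s\},\qquad \rho(D)=2^{-|D|}\max_v|\{A\subseteq D:u(A)=v\}|,$$
and write $\Sigma_s=\Sigma_s([n])$. The set $D$ is *dissociated* if its subsets have distinct sums, that is, if $\rho(D)=2^{-|D|}$.

Fixing the part of a set outside $D$ shows that
$$|H_v|\le\rho(D)\,2^n\qquad\text{for all }v\text{ and }D. \tag{1}$$
Splitting a set into its parts in $D$ and outside $D$ shows that
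$$|\Sigma_s(D\cup D')|\le|\Sigma_s(D)|\cdot|\Sigma_s(D')|. \tag{2}$$

**Lemma 6.** *For all $D$ and $s\geq 0$, we have $\rho(D)\cdot|\Sigma_s(D)|\le10^s$.*

*Proof.* Let $y_j$, for $j\in D$, be independent random integers with $\Pr[y_j=k]=\frac9{11}10^{-|k|}$. Put $Z=\sum_{j\in D}u_jy_j$.

Let $A\subseteq D$ with $|A|\le s$. Adding the indicator vector of $A$ to an outcome of $y$ decreases its probability by a factor of at most $10^s$. Hence $\Pr[Z=u(A)]\ge10^{-s}\Pr[Z=0]$. Summing over the distinct values of $u(A)$ gives
$$|\Sigma_s(D)|\cdot\Pr[Z=0]\le10^s .$$

It remains to show that $\rho(D)\le\Pr[Z=0]$. Summing two geometric series gives, for real $x$,
$$\mathbb E\,e^{2\pi i xy_j}=\frac1{1+\frac{40}{81}\sin^2\pi x}\ \ge\ 1-\tfrac12\sin^2\pi x=\frac{1+\cos^2\pi x}2\ \ge\ |\cos\pi x| .$$
Fourier inversion, applied first to the sum of a uniformly random subset of $D$ and then to $Z$, yields
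$$\rho(D)\le\int_0^1\prod_{j\in D}|\cos\pi\theta u_j|\,d\theta\le\int_0^1\mathbb E\,e^{2\pi i\theta Z}\,d\theta=\Pr[Z=0].\qquad∎$$

**Lemma 7.** *Let $s\geq 1$. If no $s$-element set is dissociated, then $|\Sigma_{2^\ell s}|\le|\Sigma_s|^{\ell+1}$ for every integer $\ell\ge0$.*

*Proof.* Every set with at least $s$ elements has two distinct subsets with the same sum. Deleting their intersection gives disjoint subsets $P,Q$, not both empty, with $u(P)=u(Q)$. Name them so that $|P|\le|Q|$.

Let $|X|\le2t$. Remove such pairs from $X$ until a set $A$ with $|A|<s$ remains, and let $X'$ be the union of the removed sets $P$. Then $u(X)=u(A)+2u(X')$ and $|X'|\le t$. Thus $|\Sigma_{2t}|\le|\Sigma_s|\,|\Sigma_t|$, and the lemma follows by induction on $\ell$. ∎

## 4. Subset convolution inside fibers

Let $\mathcal X\subseteq H_v$ and $\mathcal Y\subseteq H_{v'}$ be given as lists. To compute $\mathcal X\sqcup\mathcal Y$, we convolve only on the coordinates outside a set $D$, and recover the coordinates in $D$ from the total weight. In the next two lemmas, $|D|\le n/2$ and $E=[n]\setminus D$.

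**Lemma 8.** *For any $T\subseteq D$, the family $\mathcal X\sqcup\{Y\in\mathcal Y:Y\cap D=T\}$ can be computed in time $O^*(\rho(D)2^n)$.*

*Proof.* Partition $2^D$ into $\rho(D)2^{|D|}$ classes so that the sets in each class have distinct sums. For each class $\mathcal C$, put
$$\mathcal A_{\mathcal C}=\{X\cap E: X\in\mathcal X,\ X\cap D\in\mathcal C,\ X\cap T=\emptyset\}.$$
Also put
$$\mathcal B=\{Y\cap E:Y\in\mathcal Y,\ Y\cap D=T\}.$$
All these families are built in one pass over the two lists. Compute each $\mathcal A_{\mathcal C}\sqcup\mathcal B$ by subset convolution on $E$.

Suppose $Z\in\mathcal A_{\mathcal C}\sqcup\mathcal B$ arises from $X$ and $Y$. Then $X$ and $Y$ are disjoint on $E$. They are disjoint on $D$ because $X\cap T=\emptyset$. Moreover,
$$u(X\cap D)=v+v'-u(Z)-u(T).$$
So $X\cap D$ is the unique member $C$ of $\mathcal C$ with this sum. We look it up and output $Z\cup T\cup C=X\cup Y$. Every required union is output when the class containing its $X\cap D$ is processed.

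The convolutions take total time $O^*(\rho(D)2^{|D|}2^{|E|})=O^*(\rho(D)2^n)$. This also covers reading the lists, by (1), and forming the classes, since $2^{|D|}\le2^{|E|}\le\rho(D)2^n$. ∎

**Lemma 9.** *Given a dissociated set $D$ of size $s\le n/2$, the family $\mathcal X\sqcup\mathcal Y$ can be computed in time $O^*(2^{n-s/13})$.*

*Proof.* For disjoint $X$ and $Y$, one of the three sets
$$X\cap D,\qquad Y\cap D,\qquad D\setminus(X\cup Y)$$
has at most $s/3$ elements. By Hoeffding's inequality, there are at most $2^se^{-s/18}\le2^{12s/13}$ sets $T\subseteq D$ with $|T|\le s/3$. For each such $T$, we handle each of the three possibilities in time $O^*(2^{n-s})$.

Lemma 8 handles $Y\cap D=T$ and, by symmetry, $X\cap D=T$.

For the third possibility, put $C=D\setminus T$ and compute
$$\{X\cap E:X\in\mathcal X,\ X\cap D\subseteq C\}\ \sqcup\ \{Y\cap E:Y\in\mathcal Y,\ Y\cap D\subseteq C\}.$$
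For each member $Z$ with $u(Z)+u(C)=v+v'$, output $Z\cup C$. Every disjoint union $X\cup Y$ with $D\setminus(X\cup Y)=T$ is output.

Conversely, suppose $Z\cup C$ is output and $Z$ arises from $X$ and $Y$. Then $u(X\cap D)+u(Y\cap D)=u(C)$. Since $X\cap D\subseteq C$, this says that $u(Y\cap D)=u(C\setminus X)$. As $D$ is dissociated, $Y\cap D=C\setminus X$. Hence $X$ and $Y$ are disjoint and their union is $Z\cup C$. ∎

Call $u$ **$d$-rich** if $|\Sigma_d|>2^{d/20}$, and **$d$-poor** otherwise.

**Proposition 10.** *Let $K\le d\le n$, and let $u$ be $d$-rich. Then every fiber of $u$ has at most $2^{n-\gamma d}$ members. Moreover, if $\mathcal X\subseteq H_v$, $\mathcal Y\subseteq H_{v'}$, and all members of $\mathcal Y$ have size at most $d$, then $\mathcal X\sqcup\mathcal Y$ can be computed deterministically in time $O^*(2^{n-\gamma d})$.*

*Proof.* Put $s=\lceil d/K\rceil$. Then
$$d\le Ks\le2d,\qquad s\le2^{-17}n,\qquad s/13\ge\gamma d .$$
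Search exhaustively for a dissociated set of size $s$. This takes time $O^*(\binom ns2^s)\le O^*(2^{n/100})$. If one exists, (1) and Lemma 9 prove both claims.

Suppose there is none. Lemma 7 with $\ell=18$ gives $2^{d/20}<|\Sigma_{Ks}|\le|\Sigma_s|^{19}$. Therefore
$$\log|\Sigma_s|>\frac d{380}\ge\frac{Ks}{760}>344s .$$
By Lemma 6, every fiber has at most $2^{n-340s}$ members, which proves the first claim.

Split $[n]$ into four parts of size at most $\lceil n/4\rceil$. By (2), one part $U$ satisfies $|\Sigma_s(U)|\ge2^{86s}$. Find it by exhaustive search and construct the family $\mathcal D$ of Lemma 5. Call $D\in\mathcal D$ *good* if $\rho(D)\le n2^{-42s}$, and test this exhaustively for each $D$. These steps take time $O^*(2^{20s}6^{n/4})\le O^*(2^{0.65n})$.

We claim that every set $Y$ with $|Y|\le d$ is disjoint from some good $D$. Since $|Y|\le Ks$, we have $|\Sigma_s(U\cap Y)|\le(eK)^s\le2^{20s}$. By (2),
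$$|\Sigma_s(U\setminus Y)|\ge2^{66s}.$$
For each of these sums, choose a set $A\subseteq U\setminus Y$ with $|A|\le s$ that attains it. By Lemma 5, each $A$ lies in a member of $\mathcal D$ that is disjoint from $Y$. Hence one such member $D$ has
$$|\Sigma_s(D)|\ge2^{66s}/|\mathcal D|\ge2^{46s}/n .$$
Lemma 6 gives $\rho(D)\le10^sn2^{-46s}\le n2^{-42s}$, which proves the claim.

Now apply Lemma 8 with $T=\emptyset$ to every good $D$. By the claim, the union of the outputs is $\mathcal X\sqcup\mathcal Y$. These calls take total time $O^*(2^{20s}\cdot2^{n-42s})\le O^*(2^{n-\gamma d})$. ∎

## 5. Packings with most items in large bins

**Proposition 11.** *Let $0\le q\le m$ and $K\le d_0\le n$ be given integers. There is a deterministic algorithm with running time*
$$O^*\big(2^{\,n-\gamma d_0+q}+(n+1)^q\,2^{0.992n}\big)$$
*that accepts only feasible instances. It accepts whenever some packing places at least $9n/10$ items in bins $j\le q$ with $|S_j|\ge d_0$.*

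The rest of this section proves the proposition.

### 5.1 A precision for each bin size

Replace each $w_i$ by $(n+1)w_i$ and each $c_j$ by $(n+1)c_j+n$. The same sets fit in each bin as before. Every set $S$ that fits in bin $j$ now leaves *slack* $c_j-w(S)\ge n$.

For $k\ge0$ put $w^{(k)}_i=\lfloor w_i/2^k\rfloor$. For every set $X$,
$$w(X)/2^k-n\ \le\ w^{(k)}(X)\ \le\ w(X)/2^k. \tag{3}$$
For $d_0\le d\le n$, let $k(d)$ be the least $k\ge0$ such that $w^{(k)}$ is $d$-poor. It is at most the bit length of the weights, since the zero vector is $d$-poor. Let $V_d$ be the set $\Sigma_d$ for the vector $w^{(k(d))}$, so that $|V_d|\le2^{d/20}$.

All $k(d)$ and $V_d$ can be computed in time $O^*(2^{n/20})$. To test whether a vector $u$ is $d$-poor, compute the sets $\{u(A):A\subseteq[i],\ |A|\le t\}$ for $i\le n$ and $t\le d$ by recursion on $i$. Each is a subset of $\Sigma_d$, so we may stop as soon as one has more than $2^{d/20}$ elements.

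Fix a packing as in the proposition. Call bin $j$ *large* if $j\le q$ and $|S_j|\ge d_0$. Call a large bin *loose* if
$$c_j-w(S_j)\ge n\,2^{k(|S_j|)},$$
and *tight* otherwise. Since every slack is at least $n$, a tight bin with $d$ items has $k(d)\ge1$. By the minimality of $k(d)$, the vector $w^{(k(d)-1)}$ is then $d$-rich.

We run the two algorithms below and accept if either accepts.

### 5.2 At least $n/3$ items lie in loose bins

**Algorithm.** Enumerate all choices of

* a set $J\subseteq[q]$;
* integers $d_j\ge d_0$ for $j\in J$, with $\sum_{j\in J} d_j\le n$;
* values $a_j\in V_{d_j}$ for $j\in J$.

There are at most $(n+1)^q2^{n/20}$ choices. For each choice, replace every bin $j\in J$ by two bins $j'$ and $j''$. Both use the weight vector $w^{(k(d_j))}$, and their capacities are
$$a_j\qquad\text{and}\qquad\lfloor c_j/2^{k(d_j)}\rfloor-n-a_j .$$
Discard the choice if a capacity is negative. Put the bins $j'$ first, then the unchanged bins in index order, and then the bins $j''$.

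For each $\chi$ from Lemma 4 with $|\chi([n])|\le2n^{3/4}$, put $U=\{i:\chi_i=1\}$ and
$$\mathcal G_\chi=\{X:\ X\subseteq U,\ \text{ or }\ X\supseteq U,\ \text{ or }\ \chi(X)\ge\chi([n])/2+n/7\}.$$
Run Lemma 3 on the new sequence of bins with the family $\mathcal G_\chi$. Accept if it packs $[n]$.

**Running time.** By Hoeffding's inequality,
$$|\mathcal G_\chi|\le2\cdot2^{n/2+n^{3/4}}+2^ne^{-2n/49}=O(2^{0.942n}).$$
Membership depends only on $|X\cap U|$ and $|X\setminus U|$, so the family can be listed in time $O^*(|\mathcal G_\chi|)$. The total time is $O^*((n+1)^q2^{0.992n})$.

**Soundness.** Let $S$ be the union of the contents of $j'$ and $j''$, and put $k=k(d_j)$. Then $w^{(k)}(S)\le c_j/2^k-n$, so $w(S)\le c_j$ by (3). Merging each pair of new bins therefore gives a packing of the original instance.

**Completeness.** Let $J$ be the set of loose bins, and let $\Lambda$ be the set of their items. Suppose $|\Lambda|\ge n/3$. Order the items with $\Lambda$ first, followed by the other items bin by bin in index order. Take the vector $\chi$ that Lemma 4 provides for this ordering.

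Choose $d_j=|S_j|$ and $a_j=w^{(k(d_j))}(S_j\cap U)\in V_{d_j}$. Looseness and (3) give
$$w^{(k(d_j))}(S_j)\le\lfloor c_j/2^{k(d_j)}\rfloor-n .$$
Thus $S_j\cap U$ fits in $j'$, and $S_j\setminus U$ fits in $j''$.

The resulting packing has a filling order with three phases: first $\Lambda\cap U$, then $[n]\setminus\Lambda$ in the order chosen above, and finally $\Lambda\setminus U$. A prefix ending in the first phase is contained in $U$. A prefix ending in the third phase contains $U$.

A prefix ending in the second phase has the form $X=P\setminus(\Lambda\setminus U)$, where $P\supseteq\Lambda$ is a prefix of the ordering used for Lemma 4. For large $n$,
$$\chi(X)=\chi(P)+\frac{|\Lambda|-\chi(\Lambda)}2\ \ge\ \frac n6-3n^{3/4}\ \ge\ \frac{\chi([n])}2+\frac n7 .$$
All prefixes lie in $\mathcal G_\chi$, so the algorithm accepts.

### 5.3 Fewer than $n/3$ items lie in loose bins

In this case at most $n/3+n/10=13n/30$ items lie outside the tight bins. Write $c(J)=\sum_{j\in J}c_j$.

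**Algorithm.** We compute a family $\mathcal R_J$ for every $J\subseteq[q]$. Initially $\mathcal R_\emptyset=\{\emptyset\}$ and all other families are empty. Process the sets $J$ in order of size.

For each $j\in[q]\setminus J$ and each integer $d\in[d_0,n]$ with $k:=k(d)\ge1$, put $u=w^{(k-1)}$. For all integers $v,v'$ satisfying
$$0\le\frac{c(J)}{2^{k-1}}-v\le(2q+1)n,\qquad 0\le\frac{c_j}{2^{k-1}}-v'\le3n, \tag{4}$$
form the families
$$\mathcal X=\{X\in\mathcal R_J:u(X)=v\},\qquad \mathcal Y=\{Y:u(Y)=v',\ |Y|=d,\ w(Y)\le c_j\}.$$
Compute $\mathcal X\sqcup\mathcal Y$ by Proposition 10, which applies because $u$ is $d$-rich. Add the result to $\mathcal R_{J\cup\{j\}}$.

Finally, for each $J$, find all sets of size at most $13n/30$ that can be packed into the bins $[m]\setminus J$. This is Lemma 3 with $\mathcal G$ the family of all sets of size at most $13n/30$. Accept if one of the sets found has its complement in $\mathcal R_J$.

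**Running time.** Each $J$ involves polynomially many tuples $(j,d,v,v')$. By Proposition 10, every fiber involved has at most $2^{n-\gamma d_0}$ members. Each $\mathcal R_J$ with $J\ne\emptyset$ lies in polynomially many such fibers, and $\mathcal Y$ is obtained by listing one fiber and filtering it. So all the families are computed in time $O^*(2^q2^{n-\gamma d_0})$.

There are at most $2^ne^{-2n/225}\le2^{0.988n}$ sets of size at most $13n/30$. Hence the final step takes time $O^*(2^q2^{0.988n})$.

**Soundness.** The definition of $\mathcal Y$ checks the capacity with the unrounded weights. By induction, every member of $\mathcal R_J$ can be packed into the bins of $J$. Acceptance therefore implies that a packing exists.

**Completeness.** List the tight bins as $j_1,\dots,j_t$ in nondecreasing order of $k(|S_j|)$, so that the finest precision comes first. Put
$$J_i=\{j_1,\dots,j_i\},\qquad X_i=S_{j_1}\cup\dots\cup S_{j_i}.$$
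We show by induction that $X_i\in\mathcal R_{J_i}$. This holds for $i=0$.

For the step, put $d=|S_{j_i}|$, $k=k(d)\geq 1$ and $u=w^{(k-1)}$. By the choice of order, each of the bins $j_1,\dots,j_i$ has slack less than $n2^k$. Therefore
$$0\le c(J_{i-1})-w(X_{i-1})\le qn2^k,\qquad 0\le c_{j_i}-w(S_{j_i})\le n2^k .$$
By (3), the values $v=u(X_{i-1})$ and $v'=u(S_{j_i})$ satisfy (4) for $J=J_{i-1}$ and $j=j_i$. For this tuple we have $X_{i-1}\in\mathcal X$ and $S_{j_i}\in\mathcal Y$. Hence $X_i\in\mathcal R_{J_i}$.

The complement of $X_t$ has at most $13n/30$ items and can be packed into the remaining bins, so the algorithm accepts. This proves Proposition 11. ∎

### 5.4 Proof of Theorem 1

Apply Proposition 11 with $q=m$ and $d_0=\lceil n/(10m)\rceil$. Since $m\le\sqrt n$, we have $K\le d_0\le n$ for large $n$. In any packing, the bins with fewer than $d_0$ items hold fewer than $n/10$ items in total. So the algorithm accepts exactly the feasible instances.

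The assumption $m\le2^{-14}\sqrt n$ gives $m\le2^{-28}n/m$. Therefore
$$\gamma d_0-q\ \ge\ \Big(\frac{2^{-22}}{10}-2^{-28}\Big)\frac nm\ \ge\ 2^{-26}\,\frac nm .$$
The second term of the running time is at most $(n+1)^{\sqrt n}2^{0.992n}=O(2^{0.993n})$, which is also within the claimed bound. ∎

## 6. Any number of bins: proof of Theorem 2

Suppose there are $t\le c\sqrt n$ distinct capacities, where $c\le1$ will be chosen at the end. A *selection* is a sub-multiset of the capacities with at most $\sqrt n$ elements. The number of selections is
$$N\le\binom{\lfloor\sqrt n\rfloor+t}{t}\le(2e/c)^{c\sqrt n}. \tag{5}$$
Put $d_0=\lceil2^{12}\sqrt n\rceil$. If the instance is feasible, fix a packing, and call a bin *small* if it has fewer than $d_0$ items. We again run two algorithms, each of which accepts only feasible instances.

### 6.1 Small bins hold at most $n/10$ items

At most $n/d_0\le2^{-12}\sqrt n$ bins are not small. For each selection of size $q\le2^{-12}\sqrt n$, renumber the bins so that the first $q$ have the selected capacities, and apply Proposition 11.

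Bins of equal capacity are interchangeable. So the call whose selection consists of the capacities of the non-small bins accepts. Since $\gamma d_0-q\ge2^{-11}\sqrt n$, the total time is $O^*(N\,2^{n-2^{-11}\sqrt n})$.

### 6.2 Small bins hold more than $n/10$ items

**Algorithm.** Put $f=\lfloor n/(200d_0)\rfloor=\Theta(\sqrt n)$, and partition $[n]$ into blocks of sizes between $f$ and $2f$. For a block $F$, define
$$\mathcal G_F=\Big\{X:\ \big||X|-\tfrac n2\big|\ge\tfrac n{200}\ \text{ or }\ \big||X\cap F|-\tfrac{|F|}2\big|\ge\tfrac{|F|}{40}\Big\}.$$
Sort the capacities. For each selection, form two sequences by moving the selected capacities to the front or to the back, keeping both groups sorted. Run Lemma 3 on each sequence with each family $\mathcal G_F$. Accept if some run packs $[n]$.

**Running time.** Hoeffding's inequality gives
$$|\mathcal G_F|\le2^{n+1}\big(e^{-n/20000}+e^{-f/800}\big)=2^{n-\Omega(\sqrt n)}.$$
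Membership depends only on $|X\cap F|$ and $|X\setminus F|$, so the family can be listed in time $O^*(|\mathcal G_F|)$. The total time is $O^*(N\,2^{n-\Omega(\sqrt n)})$.

**Completeness.** Take a filling order of the fixed packing, with the bins sorted by capacity. Let $P^-$ and $P^+$ be its prefixes of lengths $\lfloor0.48n\rfloor$ and $\lfloor0.52n\rfloor$. Put $B=P^+\setminus P^-$, and let $M$ be the set of items in small bins.

For large $n$ we have $|M|-|B|\ge n/20$. By averaging, some block $F$ satisfies
$$|F\cap M|-|F\cap B|\ge|F|/20 .$$
Let $Z$ be the union of the small bins that meet $F$. There are at most $2f\le\sqrt n$ such bins, so their capacities form a selection. Also $|Z|\le2fd_0\le n/100$ and $F\cap Z=F\cap M$. Hence
$$|F\cap(P^-\cup Z)|-|F\cap(P^+\setminus Z)|=|F\cap Z|-|F\cap(B\setminus Z)|\ge|F|/20 .$$
Consequently, at least one of the following two cases holds.

*Case 1: $|F\cap(P^-\cup Z)|\ge|F|/2+|F|/40$.* Move the bins forming $Z$ to the front, preserving the order within each of the two groups. Then $P^-\cup Z$ is a prefix of size at most $0.49n$. Every prefix whose size is within $n/200$ of $n/2$ contains it, and so lies in $\mathcal G_F$.

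*Case 2: $|F\cap(P^+\setminus Z)|\le|F|/2-|F|/40$.* Move the bins forming $Z$ to the back in the same way. Then $P^+\setminus Z$ is a prefix of size at least $0.51n-1$. Every prefix whose size is within $n/200$ of $n/2$ is contained in it, and so lies in $\mathcal G_F$.

All other prefixes lie in $\mathcal G_F$ because of their size. In either case, one of the runs accepts.

### 6.3 Choosing the constant

Together, the two algorithms decide the instance in time $O^*(N\,2^{n-c_0\sqrt n})$, where $c_0>0$ is an absolute constant that does not depend on $c$. Choose $c\in(0,1]$ so that $c+c\log(2e/c)\le c_0$. By (5), the running time is $O^*(2^{n-c\sqrt n})$. ∎
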